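\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\wt}{\widetilde}

\title{Hyperbolization of big mapping tori of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a quasiconformal homeomorphism of a hyperbolic surface, of finite or infinite type, with injectivity radius bounded below, and suppose that the mapping torus $M_f$ has subexponential growth. We prove that $M_f$ is boundedly homotopy equivalent to a complete hyperbolic $3$--manifold if and only if $f$ stretches all closed curves at a uniform exponential rate in forward or backward time. The hyperbolic manifold is unique, and it is homeomorphic to $M_f$ whenever $M_f$ has an exhaustion with incompressible boundaries, of any genus. The main step is a double limit theorem, with a quasi-isometric model for the limit, in which no constant depends on the topology of the surface.
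\end{abstract}

\maketitle

\section{Introduction}

Thurston \cite{Th} proved that the mapping torus $M_f$ of a homeomorphism of a closed surface is hyperbolic exactly when $f$ is pseudo-Anosov. Finding the corresponding criterion for surfaces of infinite type is a basic problem about big mapping class groups \cite[Problem~1.7]{AIM}. It is one of the motivations for the work of Field--Kim--Leininger--Loving \cite{FKLL} and Field--Kent--Leininger--Loving \cite{FKLL2} on end-periodic homeomorphisms. An end-periodic mapping torus is the interior of a compact manifold, so Thurston's theorem for Haken manifolds supplies its hyperbolic structures. There is in general no such compactification for a map that stretches an infinite-type surface everywhere, as the affine pseudo-Anosov maps of Hooper \cite{Ho} do. The goal of this paper is to prove a hyperbolization theorem for maps of this kind.

Let $X$ be a complete hyperbolic surface with injectivity radius bounded below, and let $f\colon X\to X$ be quasiconformal. Following Bestvina and Feighn \cite{BF}, we say that $f$ \emph{flares} if there is $k>0$ so that
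\[ \max\{\ell_X(f^k(\gamma)),\ \ell_X(f^{-k}(\gamma))\}\ \geq\ 2\,\ell_X(\gamma) \]
for every closed curve $\gamma$, simple or not, where $\ell_X$ denotes geodesic length. When $X$ is closed, this is equivalent to being pseudo-Anosov.

The mapping torus carries a natural bilipschitz class of metrics; see Section~\ref{S:stacks}. It has \emph{subexponential growth} if the supremum of the volumes of its balls of radius $r$ is $e^{o(r)}$. This holds, for instance, when $X$ has subexponential growth and $f$ moves points a bounded distance. Surfaces of subexponential growth include all abelian covers of closed surfaces, and the surfaces of \cite{FKLL} with metrics that are periodic near the ends.

\begin{theorem}\label{T:main}
Let $X$ be a complete hyperbolic surface with injectivity radius bounded below, and let $f\colon X\to X$ be a quasiconformal homeomorphism for which $M_f$ has subexponential growth. The following are equivalent:
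\begin{enumerate}
\item $f$ flares;
\item the universal cover of $M_f$ is Gromov hyperbolic;
\item there is a complete hyperbolic $3$--manifold $N_f$ and a proper homotopy equivalence $M_f\to N_f$ that lifts to a quasi-isometry of universal covers.
\end{enumerate}
The manifold $N_f$ is unique up to isometry. If $M_f$ is exhausted by compact submanifolds whose boundaries are incompressible in $M_f$, then the map in {\rm(3)} is properly homotopic to a homeomorphism.
\end{theorem}

The equivalence of (1) and (2) is a form of the combination theorem \cite{BF,MS}. The new implication is from (2) to (3). For closed $X$ it is Thurston's theorem. In general $\pi_1M_f$ is infinitely generated, and we assume no periodicity of $X$ or of $f$.

As in the closed case, the hyperbolic structure is a limit of quasi-Fuchsian ones. Convergence has nothing to do with the presence of $f$. It holds for any \emph{$K$--stack}, that is, any bi-infinite sequence of hyperbolic surfaces $X_k$ with injectivity radius at least $1/K$ in which consecutive terms are joined by $K$--quasiconformal maps, provided its total space $E\cong X_0\times\R$ satisfies the same two hypotheses.

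\begin{theorem}\label{T:double}
Let $(X_k)$ be a $K$--stack. Suppose that the universal cover $\wt E$ of its total space is $\delta$--hyperbolic, and that balls of radius $r$ in $E$ have volume at most $V(r)=e^{o(r)}$. Then, after conjugation in $\Isom(\HH^3)$, the quasi-Fuchsian representations $Q(X_{-n},X_n)$ converge to a discrete, faithful representation $\rho$ of $\pi_1X_0$. There is a $\rho$--equivariant quasi-isometry $\wt E\to\HH^3$ whose constants depend only on $K$, $\delta$ and $V$. Up to conjugacy, $\rho$ is the only representation admitting an equivariant quasi-isometry.
\end{theorem}

For closed surfaces of a fixed genus, this is the bounded geometry model of Minsky \cite{Mi}, Mosher \cite{Mo} and Bowditch \cite{Bo}. Theorem~\ref{T:double} also says something new about closed surfaces, since a bound on growth replaces the bound on genus.

Call a holomorphic quadratic differential on $X$ \emph{uniform} if the identity of $\wt X$ is a quasi-isometry between its flat metric and the hyperbolic metric. Call $f$ \emph{uniformly pseudo-Anosov} if it is affine for such a differential, with derivative ${\rm diag}(\lambda,\lambda^{-1})$ for some $\lambda>1$.

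\begin{corollary}\label{C:pA}
Let $X$ and $f$ be as in Theorem~\ref{T:main}, and suppose $f$ is uniformly pseudo-Anosov. Then {\rm(1)--(3)} hold. In particular, $\pi_1M_f$ is a Kleinian group. The lift $\wt X\to\HH^3$ of the fiber extends continuously to a sphere-filling curve.
\end{corollary}

We end with two constructions of such maps, each with infinitely many independent parameters. The second gives hyperbolic mapping tori of the one-ended surface of infinite genus.

\subsection*{Outline of the paper}
Section~\ref{S:prelim} collects background. In Section~\ref{S:models} we isolate the properties of $E$ that we use and prove that (1) and (2) are equivalent. In Section~\ref{S:rep} we deduce Theorems~\ref{T:main} and~\ref{T:double} from two propositions. The first, proved in Section~\ref{S:lip}, bounds the quasi-Fuchsian representations. If they diverged they would produce a small action on a tree, and we show that the lengths of such an action grow exponentially across $E$. The second, proved in Section~\ref{S:qi} by a degree argument, says that every discrete, faithful representation satisfying these bounds is quasi-isometric to the model. Section~\ref{S:examples} contains the proof of Corollary~\ref{C:pA} and the examples.

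\subsection{Related and future work}
Infinite-type hyperbolic $3$--manifolds have been assembled along surfaces of bounded genus by Souto--Stover \cite{SS} and Brock--Minsky--Namazi--Souto \cite{BMNS}. The closest earlier result is that of Cremaschi \cite{Cr}, who characterized the hyperbolizable manifolds among those exhausted by compact hyperbolizable pieces with incompressible boundary components of bounded genus. He also showed that a locally hyperbolic manifold need not be homotopy equivalent to a hyperbolic one \cite{Cr2}. Big mapping classes with pseudo-Anosov behavior are studied by Sagman--\v Sari\'c \cite{SaSa}.

Several ideas below are borrowed. The overall plan is Thurston's \cite{Th}. Degeneration to trees is due to Morgan--Shalen, Bestvina and Paulin \cite{MoSh,Be,Pa}, and was applied to fibered manifolds by Otal \cite{Ot}. Lemma~\ref{L:tree} replaces the theorem of Skora used there, and is an analogue for trees of McMullen's inflexibility \cite{Mc}. Lemma~\ref{L:volume} is a version of the Gromov--Thurston straightening argument. Passing to a limit of extremal multiplicity is modeled on the treatment of regular mappings by David and Semmes \cite{DS}.

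Two questions remain. Without an incompressible exhaustion we obtain only the homotopy equivalence in (3), and we do not know whether $M_f$ and $N_f$ are always homeomorphic. We also do not settle whether the growth hypothesis can be removed.

\section{Preliminaries}\label{S:prelim}

\subsection{Stacks of surfaces}\label{S:stacks}
Surfaces are connected, oriented and without boundary, and homeomorphisms between them preserve orientation.

Let $(X_k)_{k\in\Z}$ be a $K$--stack, with maps $f_k\colon X_k\to X_{k+1}$. We always replace $f_k$ by the isotopic Douady--Earle map \cite{DE}. This is a diffeomorphism whose bilipschitz constant, and whose derivatives of each order, are bounded in terms of $K$. Using these maps, regard the $X_k$ as metrics $\sigma_k$ on one surface $S$. Define $\sigma_t$ for $t\in[k,k+1]$ by interpolating between $\sigma_k$ and $\sigma_{k+1}$ with a fixed smooth cutoff function. The \emph{total space} is
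\[ E=(S\times\R,\ \sigma_t+dt^2), \]
and we call $t$ the \emph{height}. The curvature of $E$ is bounded, and its injectivity radius is bounded below, in terms of $K$.

A quasiconformal map $f\colon X\to X$ defines the stack with $X_k=X$ and $f_k=f$. The map $(x,t)\mapsto(f(x),t-1)$ is then an isometry of $E$ with quotient $M_f$, and this defines the metric on $M_f$. A ball of radius $r$ in $E$ maps at most $(2r+1)$--to--one to $M_f$. So $E$ has subexponential growth if $M_f$ does.

\subsection{Kleinian groups}
Write $\ell(g)$ for the translation length of an isometry. For a finite set $P\subset\PSL_2(\mathbb C)$ containing the identity, let $P^2$ be the set of products of two of its elements, and put
\[ \mu(P)=\inf_{p\in\HH^3}\ \max_{g\in P}\ d(p,gp). \]

\begin{lemma}\label{L:kleinian}
There is an absolute constant $C_0$ with the following properties.
\begin{enumerate}
\item[(a)] If $a,b$ freely generate a discrete group, and each of them moves both $p$ and $q$ at most $s$, then $d(p,q)\leq 6s+C_0$.
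\item[(b)] $\mu(P)\leq\max_{g\in P^2}\ell(g)+C_0$.
\item[(c)] For each $s$ there is $\epsilon>0$ so that, if two non-commuting elements of a torsion-free Kleinian group move $p$ at most $s$, then every nontrivial element moves $p$ at least $\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), place $p$ and $q$ on the vertical axis of the upper half-space at heights $e^{\pm h}$. For the point $p_t$ at height $t$ on this axis,
\[ 2\cosh d(p_t,gp_t)=|g_{11}|^2+|g_{22}|^2+t^{-2}|g_{12}|^2+t^2|g_{21}|^2 .\]
So the entries of $a^{\pm1}$ and $b^{\pm1}$ are $O(e^{s/2})$, and the off-diagonal ones are $O(e^{s/2-h})$. Hence $[a,b]$ and $a[a,b]a^{-1}$ are both $I+O(e^{3s-h})$. They do not commute, so the Margulis lemma bounds $h-3s$ from above.

Part (b) is \cite[Theorem~1.4]{BrF}. For (c), if $\epsilon$ is small enough, then a point moved less than $\epsilon$ lies at depth greater than $s$ in a component of the Margulis thin part \cite{BM}. Both elements would preserve that component, whose stabilizer is abelian.
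\end{proof}

Simultaneous uniformization applies to quasiconformally equivalent hyperbolic surfaces $Y,Z$ of any topological type. It gives a discrete, faithful representation $Q(Y,Z)$ satisfying Bers' inequality \cite{Bers}:
\begin{equation}\label{E:bers}
\ell\big(Q(Y,Z)(\gamma)\big)\leq 2\min\{\ell_Y(\gamma),\ell_Z(\gamma)\}.
\end{equation}
We also use the following form of Sullivan's rigidity theorem, which does not require finite generation; see \cite{Su} and \cite[Chapter~2]{Mc}.

\begin{theorem}\label{T:sullivan}
If the injectivity radius of the manifold $\HH^3/\Gamma$ is bounded above, then every quasiconformal homeomorphism of the sphere that conjugates $\Gamma$ into $\Isom(\HH^3)$ extends to an isometry of $\HH^3$.
\end{theorem}

\subsection{Hyperbolic spaces and trees}
The next theorem is the case of \cite[Theorem~4.3, Theorem~5.3 and Proposition~5.8]{MS} in which the base is a line and the fibers are hyperbolic planes; see also \cite{BF,Bo}.

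\begin{theorem}\label{T:combination}
Let $\tilde f$ be a lift of $f$ to $\wt X$. The space $\wt M_f$ is Gromov hyperbolic if and only if there are $k$ and $d_0$ so that
\begin{equation}\label{E:segments}
\max_\pm\ d(\tilde f^{\pm k}x,\tilde f^{\pm k}y)\geq 2\,d(x,y)\quad\mbox{whenever } x,y\in\wt X \mbox{ and } d(x,y)\geq d_0.
\end{equation}
In this case the inclusion $\wt X\to\wt M_f$ extends continuously to the boundaries.
\end{theorem}

The following is due to Mineyev \cite{Min} for Cayley graphs, and to Mineyev--Monod--Shalom \cite{MMS} in general.

\begin{theorem}\label{T:mineyev}
In a hyperbolic graph of bounded degree one can assign to each pair of vertices a finite real $1$--chain $q(a,b)=-q(b,a)$ with boundary $b-a$, equivariantly under automorphisms, so that $\|q(a,b)+q(b,c)+q(c,a)\|_1$ is bounded.
\end{theorem}

An action of a torsion-free hyperbolic group on an $\R$--tree is \emph{small} if arc stabilizers are cyclic. We count the trivial group as cyclic. Guirardel \cite{Gu} proved the following.

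\begin{theorem}\label{T:guirardel}
Every minimal small action of a hyperbolic group on an $\R$--tree is a limit, in the equivariant Gromov topology, of small actions on simplicial metric trees.
\end{theorem}

Thus, given finitely many points of the tree and finitely many group elements, one can find points in a small simplicial tree whose translates by these elements have nearly the same mutual distances. Translation lengths are continuous in this topology.

\subsection{Open 3--manifolds}
An open $3$--manifold $M$ is \emph{end-irreducible} if for each compact $A$ there is a compact $B$ so that every loop in $M-B$ that is null-homotopic in $M$ is null-homotopic in $M-A$. This property is invariant under proper homotopy equivalence. It holds when $M$ has a compact exhaustion whose boundaries are incompressible in $M$. Brown and Tucker \cite[Theorem~4.2]{BT} extended Waldhausen's theorem as follows.

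\begin{theorem}\label{T:BT}
A proper homotopy equivalence between orientable, irreducible, end-irreducible open $3$--manifolds is properly homotopic to a homeomorphism.
\end{theorem}

\section{Models}\label{S:models}

We will repeatedly pass to limits of total spaces, so we record the properties we need in a form that survives this. Give each triangulated $3$--manifold the path metric in which every tetrahedron is regular with unit sides. Fix a constant $D$ and increasing functions $\kappa$ and $V$, with $V(r)=e^{o(r)}$.

\begin{definition}
A \emph{model} is a connected, oriented, triangulated $3$--manifold $E$, with universal cover $\wt E$ and deck group $G$, such that:
\begin{enumerate}
\item[(M1)] each vertex lies in at most $D$ simplices;
\item[(M2)] $\wt E$ is $D$--hyperbolic, and each ball of radius $r$ in it is contractible inside the concentric ball of radius $\kappa(r)$;
\item[(M3)] every finite real $3$--chain $z$ in $\wt E$ satisfies $\|z\|_1\leq D\|\partial z\|_1$;
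\item[(M4)] each ball of radius $r$ in $E$ contains at most $V(r)$ vertices; and
\item[(M5)] any two non-commuting elements of $G$ freely generate a free group, and each point of $\wt E$ is moved at most $D$ by both members of some such pair.
\end{enumerate}
A constant is \emph{uniform} if it depends only on the data $(D,\kappa,V)$.
\end{definition}

\begin{proposition}\label{P:model}
Under the hypotheses of Theorem~\ref{T:double}, the total space is bilipschitz homeomorphic to a model. The bilipschitz constant and the data depend only on $K$, $\delta$ and the growth bound.
\end{proposition}

\begin{proof}
A manifold with bounded curvature and injectivity radius bounded below has a bilipschitz triangulation of bounded degree; see e.g.\ \cite{BDG}. This gives (M1), (M4) and hyperbolicity. A ball of radius $r$ in $\wt E$ lies in the product of a disk in one fiber with an interval, both of size bounded in terms of $r$ and $K$. This gives the rest of (M2).

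A compact region in $\HH^2$ has area at most its perimeter. Integrating over the height, the volume of a finite union of tetrahedra in $\wt E$ is at most a constant times the area of its boundary. Applying this to the superlevel sets of $|z|$ gives (M3).

Two-generator subgroups of $\pi_1S$ are free, so non-commuting pairs generate freely. Suppose the elements moving a point $x\in\wt X_k$ at most $2r$ all commute. Then the ball of radius $r$ about the image of $x$ in $X_k$ has the same area as a ball of radius $r$ in $\HH^2$, or in a hyperbolic cylinder with core length at least $2/K$. That area is exponentially large in $r$. Thickening the ball by a unit interval of heights contradicts the growth bound once $r$ is large. This proves (M5).
\end{proof}

For the stack of a homeomorphism we choose the triangulation on $M_f$ and lift it. The next two lemmas hold in any model.

\begin{lemma}\label{L:acyl}
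For each $s$ there is $R$, depending only on $s$ and the data, with the following property. If $d(x,y)\geq R$, and $a,b\in G$ each move both $x$ and $y$ at most $s$, then $a$ and $b$ commute.
\end{lemma}

\begin{proof}
Words of length at most $j$ in $a,b$ move $x$ and $y$ at most $js$. Suppose $R$ is large compared with $js$. By hyperbolicity, these words send a vertex near the midpoint of $[x,y]$ into a uniform neighborhood of a subsegment of $[x,y]$ of length $2js$. That neighborhood contains $O(js+1)$ vertices. If $a$ and $b$ did not commute, the words would give at least $3^j$ distinct vertices, which is impossible for large $j$.
\end{proof}

\begin{lemma}\label{L:filling}
There are uniform constants $c,C>0$ with the following property. Let $A\subset\wt E$ be nonempty, and give each cell $e$ of the dual cell complex the weight $\exp(-c\,d(e,A))$. Then every finite $1$--cycle mod $2$ in the dual complex bounds a finite $2$--chain whose total weight is at most $C$ times that of the cycle.
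\end{lemma}

\begin{proof}
It suffices to treat a closed edge path. The dual $1$--skeleton is uniformly hyperbolic. So there is a uniform $k$ such that every nonconstant closed edge path has a non-geodesic subpath with at most $k$ edges \cite[III.H.1.13]{BH}. Replace this subpath by a geodesic, which has fewer edges, and let $w$ be the weight of one of the removed edges.

If $c$ is small in terms of $k$, all the edges involved have weights so close to $w$ that the weight of the path drops by at least $w/2$. By (M1) and (M2), the old and new paths differ by the boundary of a $2$--chain of weight $O(w)$. Repeat until the path is constant, and add up these chains.
\end{proof}

The same argument with $c=0$ applies to the triangulation itself, with real coefficients. A finite real $1$--cycle is a sum of multiples of loops without cancellation, so it bounds a $2$--chain of at most $C$ times its norm.

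\begin{lemma}\label{L:flare}
Conditions {\rm(1)} and {\rm(2)} of Theorem~\ref{T:main} are equivalent.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:combination}, we must compare flaring with \eqref{E:segments}. Applying \eqref{E:segments} to $x$ and $\gamma^jx$ and letting $j\to\infty$ shows that $f$ flares.

Conversely, suppose $f$ flares. If $f^{k}$ doubles the length of $\gamma$, then flaring applied to $f^k(\gamma)$ shows that $f^k$ doubles it again, and likewise for $f^{-k}$. So after replacing $k$ by a multiple, we may replace the factor $2$ by $100$.

The proof of (M5) did not use hyperbolicity of $\wt E$. So each point of $\wt X$ is moved a bounded distance by a non-commuting pair. Given $x,y\in\wt X\subset\HH^3$, let $P$ consist of the identity and such a pair for each of $x$ and $y$. By Lemma~\ref{L:kleinian}(a), $d(x,y)\leq12\mu(P)+O(1)$. By (b), some $\gamma\in P^2$ has $\ell_X(\gamma)\geq d(x,y)/12-O(1)$. On the other hand,
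\[ \ell_X(f^{\pm k}(\gamma))\leq 4\,d(\tilde f^{\pm k}x,\tilde f^{\pm k}y)+O_k(1). \]
Since $100/48>2$, we obtain \eqref{E:segments} when $d(x,y)$ is large.
\end{proof}

\section{A representation from a stack}\label{S:rep}

\subsection{Realizations}
An \emph{$L$--realization} of a model $E$ is a discrete, faithful representation $\rho\colon G\to\PSL_2(\mathbb C)$ together with an $L$--Lipschitz, $\rho$--equivariant map $u\colon\wt E\to\HH^3$.

\begin{proposition}\label{P:lip}
Under the hypotheses of Theorem~\ref{T:double}, there is a uniform $L$ with the following property. The representations $Q(X_{-n},X_n)$ can be conjugated so that every subsequence has a further subsequence converging to the representation of an $L$--realization of $E$.
\end{proposition}

\begin{proposition}\label{P:qi}
For any $L$--realization of a model, the map $u$ is a surjective quasi-isometry, with constants depending only on $L$ and the data.
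\end{proposition}

\subsection{Applications of Propositions~\ref{P:lip} and~\ref{P:qi}}
The propositions are proved in the next two sections. Assuming them, we now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{T:double}]
Let $(\rho,u)$ be a subsequential limit from Proposition~\ref{P:lip}. By Proposition~\ref{P:qi}, $u$ is a surjective quasi-isometry with uniform constants. By (M5), the injectivity radius of $\HH^3/\rho(G)$ is then at most $LD$.

Suppose $\rho'$ also admits an equivariant quasi-isometry. Composing with a coarse inverse of $u$ gives a quasi-isometry of $\HH^3$ whose boundary map is a quasiconformal conjugacy from $\rho$ to $\rho'$. By Theorem~\ref{T:sullivan}, the two are conjugate by an isometry. In particular all subsequential limits are conjugate, so the whole sequence converges after conjugation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
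Clearly (3) implies (2). By Lemma~\ref{L:flare}, it remains to assume (2) and prove the other statements. Let $(\rho,u)$ be given by Theorem~\ref{T:double} for the stack of $f$.

The group $\pi_1M_f$ acts isometrically on $\wt E=\wt M_f$. Conjugating by the boundary map of $u$, it acts on the sphere by quasiconformal maps that normalize $\rho(G)$. By Theorem~\ref{T:sullivan}, this action is a representation $\hat\rho\colon\pi_1M_f\to\Isom(\HH^3)$.

For each $g\in\pi_1M_f$, the maps $u\circ g$ and $\hat\rho(g)\circ u$ are quasi-isometries with the same constants and the same boundary values. So the distance between them is bounded independently of $g$. It follows that $\hat\rho$ is a proper action. Since $\pi_1M_f$ is torsion-free, $\hat\rho$ is discrete and faithful. Put $N_f=\HH^3/\hat\rho(\pi_1M_f)$.

Define a $\hat\rho$--equivariant map $\tilde h$ by letting it agree with $u$ at one vertex in each $\pi_1M_f$--orbit and extending barycentrically. It is Lipschitz and at bounded distance from $u$, so it is a quasi-isometry.

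By Lemma~\ref{L:kleinian}(c), $N_f$ has injectivity radius bounded below, and so it has a bilipschitz triangulation. Using (M2) one skeleton at a time, we construct an equivariant map $\HH^3\to\wt E$ whose compositions with $\tilde h$ are equivariantly homotopic to the identity maps, by homotopies with bounded tracks. Hence $\tilde h$ descends to a proper homotopy equivalence. This proves (3). Since $\tilde h$ has degree $\pm1$, the manifold $N_f$ is orientable.

The holonomies of two manifolds as in (3) are quasiconformally conjugate, so uniqueness follows from Theorem~\ref{T:sullivan}. Finally, $M_f$ and $N_f$ are irreducible, being covered by $\R^3$. If $M_f$ has an exhaustion with incompressible boundaries, then both are end-irreducible and Theorem~\ref{T:BT} applies.
\end{proof}

\section{Proof of Proposition~\ref{P:lip}}\label{S:lip}

For a vertex $x\in\wt E$, let
\[ P_x=\{g\in G\mid d(x,gx)\leq D+2\}. \]
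By (M5), $P_x\cap P_y$ contains a non-commuting pair whenever $x$ and $y$ are adjacent. There is a uniform $r_0$ so that, for each $\gamma\in P_x^2$, an edge path with at most $r_0$ edges joins $x$ to $\gamma x$.

For $r\geq r_0$, let $U=U(x,r)\subset E$ be the union of the tetrahedra meeting the closed ball of radius $r$ about the image of $x$. Let $\widehat U$ be the component of its preimage containing $x$, and let $H\leq G$ be the stabilizer of $\widehat U$. Note that $P_x^2\subset H$. The main point of this section is the following lemma.

\begin{lemma}\label{L:tree}
There are uniform constants $c,C_1>0$ with the following property. Suppose $H$ acts on a simplicial metric tree $T$ with cyclic edge stabilizers. Suppose $\varphi$ is an equivariant map from the vertices of $\widehat U$ to $T$ that sends adjacent vertices to points at most $\Lambda$ apart. Then every $\gamma\in P_x^2$ has translation length
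\[ \ell_T(\gamma)\leq C_1\,\Lambda\,V(r+1)\,e^{-cr}. \]
\end{lemma}

\begin{proof}
We may assume that $\gamma$ has an axis in $T$. Extend $\varphi$ over the edges by geodesics. Let $p$ be a point in the interior of an edge of $T$ that is neither its midpoint nor the image of a vertex. Its stabilizer $Z$ is cyclic. Let $\mathcal E$ be the set of edges of $\widehat U$ whose images contain $p$. Define
\begin{itemize}
\item $m(p)$, the number of $Z$--orbits in $\mathcal E$; and
\item $n(p)$, the number of $\langle\gamma\rangle$--orbits of points of $Hp$ on the axis of $\gamma$.
\end{itemize}
Choose one lift of each edge of $U$. Then $m(p)$ counts the points of $Hp$ on the images of these lifts. Integrating over a fundamental domain for $H$ in $T$ therefore gives
\[ \int n(p)\,dp=\ell_T(\gamma)\qquad\mbox{and}\qquad\int m(p)\,dp\leq\Lambda DV(r+1). \]
So it suffices to prove, with a uniform $C$, that
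\begin{equation}\label{E:count}
n(p)\leq Ce^{-cr}m(p).
\end{equation}

We work mod $2$ in the dual complex of $\wt E$, with the weights of Lemma~\ref{L:filling} for $A=Gx$. A set of edges determines a dual $2$--chain. Its boundary is dual to the set of triangles containing an odd number of those edges. A triangle of $\widehat U$ contains zero or two edges of $\mathcal E$, because $p$ separates $T$ into two parts. Any other triangle containing an edge of $\mathcal E$ is at distance at least $r$ from $Gx$, so its dual edge has weight $O(e^{-cr})$.

Let $\alpha\subset\widehat U$ be the bi-infinite path formed by the $\langle\gamma\rangle$--translates of a path from $x$ to $\gamma x$ with at most $r_0$ edges. Consider the proper paths $h\alpha$, indexed by $h\in H/\langle\gamma\rangle$. Their edges are dual to $2$--cells of weight uniformly bounded below, and each edge lies on at most $r_0$ of them. Call $h\alpha$ \emph{odd} if $p$ lies on the axis of $h\gamma h^{-1}$. An odd path traverses edges of $\mathcal E$ a finite, odd number of times. The group $Z$ consists of elliptic elements, so it acts freely on the set of odd paths, and it has $n(p)$ orbits there.

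Suppose first that $Z$ is trivial. Then $\mathcal E$ is dual to a finite $2$--chain $F$, and $\partial F$ has weight $O(e^{-cr}m(p))$. By Lemma~\ref{L:filling}, $\partial F=\partial F'$ for a finite chain $F'$ of weight $O(e^{-cr}m(p))$. Since $\wt E$ is contractible, $F+F'$ bounds a finite $3$--chain. Every proper bi-infinite edge path therefore crosses $F+F'$ an even number of times. So each of the $n(p)$ odd paths crosses $F'$, and $n(p)$ is at most a uniform multiple of the weight of $F'$. This is \eqref{E:count}.

Now suppose $Z=\langle z\rangle$ is infinite. Choose a set $\mathcal E_0$ of orbit representatives in $\mathcal E$, and let $F_j$ be dual to $\bigcup_{|i|\leq j}z^i\mathcal E_0$. The number of triangles of $\widehat U$ contributing to $\partial F_j$ is bounded independently of $j$. Hence $\partial F_j$ has weight at most
\[ C(2j+1)e^{-cr}m(p)+B, \]
where $C$ is uniform and $B$ does not depend on $j$. After increasing $B$, at least $(2j+1)n(p)-B$ odd paths cross $F_j$ an odd number of times. Apply the previous argument to $F_j$, divide by $2j+1$, and let $j\to\infty$. This gives \eqref{E:count} again.
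\end{proof}

Put $\rho_n=Q(X_{-n},X_n)$ and $\mu_n(x)=\mu(\rho_n(P_x))$. Choose a point $u_n(x)\in\HH^3$ realizing this infimum, equivariantly in the vertex $x$. Such points exist by Lemma~\ref{L:kleinian}(a), which also gives
\begin{equation}\label{E:adjacent}
d(u_n(x),u_n(y))\leq6\max\{\mu_n(x),\mu_n(y)\}+C_0\qquad\mbox{for adjacent } x,y.
\end{equation}
Let $L_n$ be the supremum of $\mu_n(x)$ over all vertices with height in $[-n,n]$.

\begin{lemma}\label{L:bounded}
The numbers $L_n$ are bounded by a uniform constant.
\end{lemma}

\begin{proof}
If the height of $x$ is within $j$ of $\pm n$, the elements of $P_x^2$ have $X_{\pm n}$--length bounded in terms of $j$. By \eqref{E:bers} and Lemma~\ref{L:kleinian}(b), $\mu_n(x)$ is then bounded in terms of $j$. In particular $L_n$ is finite.

Suppose the lemma fails. Then there is a sequence of stacks with the same data, and of values of $n$, along which these suprema tend to infinity. Index the sequence by $i$, and write $G_i,\rho_i,\mu_i,u_i,L_i$. Choose vertices $x_i$, with heights in $[-n,n]$, so that $\mu_i(x_i)\geq L_i/2$. By the first paragraph, the distance from the height of $x_i$ to $\pm n$ tends to infinity. Since $V$ is subexponential, we may fix $r\geq r_0$ with
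\begin{equation}\label{E:r}
7\,C_1V(r+1)e^{-cr}<\tfrac13 .
\end{equation}
Pass to a subsequence so that the pointed complexes $U(x_i,r)$ lie at heights in $[-n,n]$ and are all identified with one complex $U$.

We claim that, along a further subsequence, the maps $\pi_1U\to G_i$ all have the same kernel. Realize $G_i$ as the Fuchsian group of the surface of the stack nearest to $x_i$, with the origin of $\HH^2$ near $x_i$. Generators of $\pi_1U$ move the origin a bounded distance, so a subsequence of these representations converges. Let $H$ be the image of the limit. Each nontrivial element of $H$, or of any $G_i$, moves every point at least $2/K$. Thus $H$ is a finitely generated Fuchsian group without torsion or parabolics, and so it is convex cocompact. For the same reason, its finitely many defining relations hold in $G_i$ for large $i$. The resulting representations $H\to G_i$ converge to the inclusion, so they are eventually faithful by the stability of convex cocompact groups. This proves the claim. We may therefore identify all the pairs $(\widehat U,H)$, and $H$ is a hyperbolic group.

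By Lemma~\ref{L:kleinian}(b), after passing to another subsequence there is one element $\gamma\in H$, lying in every $P_{x_i}^2$, with $\ell(\rho_i(\gamma))\geq L_i/2-C_0$. Divide the metric of $\HH^3$ by $L_i$ and take an ultralimit based at $u_i(x_i)$. By \eqref{E:adjacent}, we get an action of $H$ on an $\R$--tree, and an equivariant map from the vertices of $\widehat U$ that sends adjacent vertices at most $6$ apart. The translation length of $\gamma$ is at least $1/2$.

Two elements fixing an arc of this tree commute, by Lemma~\ref{L:kleinian}(a). So the action is small. Project to the minimal subtree and apply Theorem~\ref{T:guirardel}. We obtain a simplicial tree $T$ as in Lemma~\ref{L:tree}, with $\Lambda=7$ and $\ell_T(\gamma)\geq1/3$. This contradicts \eqref{E:r}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lip}]
Conjugate $\rho_n$ so that $u_n$ sends a fixed vertex to a fixed point. By Lemma~\ref{L:bounded} and \eqref{E:adjacent}, every subsequence of $(\rho_n,u_n)$ has a further subsequence that converges, on $G$ and on the vertices, to some $(\rho,u)$. The barycentric extension of $u$ is uniformly Lipschitz. By Lemma~\ref{L:kleinian}(c), nontrivial elements of $G$ move the fixed point a definite distance under $\rho_n$, and hence under $\rho$. So $\rho$ is discrete and faithful.
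\end{proof}

\section{Proof of Proposition~\ref{P:qi}}\label{S:qi}

Throughout this section $L$ and the data are fixed, and constants may depend on both. We denote a realization simply by its map $u$. We must rule out that distant parts of $\wt E$ are folded onto the same part of $\HH^3$.

\subsection{Limits and degrees}
By (M5) and Lemma~\ref{L:kleinian}(c), there is $\epsilon>0$ so that every realization satisfies
\begin{equation}\label{E:thick}
d(u(x),\rho(g)u(x))\geq\epsilon\qquad\mbox{for all } x\in\wt E \mbox{ and } g\neq1.
\end{equation}

\begin{lemma}\label{L:mult}
For each $s$, the number of vertices that a realization maps into a ball of radius $s$ is bounded.
\end{lemma}

\begin{proof}
Fix one such vertex $x$. Every other one, $y$, is moved at most $D$ by a non-commuting pair, and this pair moves $u(x)$ at most $LD+4s$. By \eqref{E:thick}, only boundedly many pairs arise. By Lemma~\ref{L:acyl} and (M1), each pair arises from boundedly many $y$.
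\end{proof}

In particular $u$ is proper, so it has a degree. If $\deg u\neq0$, then $u$ is surjective.

Let $u_i\colon\wt E_i\to\HH^3$ be realizations, let $x_i$ be vertices, and let $\psi_i\in\PSL_2(\mathbb C)$ be such that $\psi_iu_i(x_i)$ is bounded. By (M1), along a subsequence the pointed, oriented coverings $(\wt E_i,x_i)\to E_i$ stabilize on larger and larger balls to a covering $\wt E'\to E'$. By (M2), $\wt E'$ is contractible. Each deck transformation $g$ agrees on larger and larger balls with elements $g_i\in G_i$ that move $x_i$ a bounded distance. Conditions (M1)--(M5) pass to $E'$.

Along a further subsequence, $\psi_iu_i$ converges to a map $u'$, and each $\psi_i\rho_i(g_i)\psi_i^{-1}$ converges to an isometry $\rho'(g)$. By \eqref{E:thick}, $\rho'$ is discrete and faithful. So $u'$ is again a realization. If all the $u_i$ equal $u$, we call $u'$ a \emph{limit of $u$}. A diagonal argument shows that a limit of a limit of $u$ is a limit of $u$.

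\begin{definition}
Two realizations are \emph{companions} if they are obtained in this way from the same $u_i$ and the same $\psi_i$, using vertices $x_i$ and $y_i$ with $d(x_i,y_i)\to\infty$.
\end{definition}

\begin{lemma}\label{L:split}
Let $u$ be a realization.
\begin{enumerate}
\item[(a)] If $u'$ is a limit of $u$, then $\deg u-\deg u'$ is the sum of the degrees of finitely many companions of $u'$, all obtained from $u$.
\item[(b)] If every limit of $u$ has degree zero, then there is $R$ so that each fiber $u^{-1}(p)$ is a finite disjoint union of compact sets of diameter at most $R$ and local degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any points $p_i\in\HH^3$, and isometries $\psi_i$ with $\psi_ip_i$ converging to a point $o$. By Lemma~\ref{L:mult}, the preimage of the closed unit ball about $p_i$ meets boundedly many tetrahedra. Along a subsequence, these fall into a fixed number of clusters, of bounded diameter, whose mutual distances tend to infinity. The clusters determine limits $u^1,\dots,u^k$ of $u$ that are pairwise companions.

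The frontier of the unit neighborhood of a cluster maps outside the unit ball about $p_i$. Also, the whole preimage of $o$ under $u^j$ lies in the limit of the $j$th cluster. So for large $i$, the local degree of $u$ over $p_i$ in that cluster is $\deg u^j$. These local degrees add up to $\deg u$.

For (a), take the $x_i$ and $\psi_i$ that define $u'$, and put $p_i=u(x_i)$. One of the clusters gives $u'$. If (b) failed, apply the above to points $p_i$ at which it fails for $R=i$, to get a contradiction.
\end{proof}

\subsection{Two consequences of subexponential growth}

\begin{lemma}\label{L:volume}
Every realization has a limit of nonzero degree.
\end{lemma}

\begin{proof}
We first construct a bounded volume cocycle on the vertex set $\mathcal V$ of $\wt E$. Take the chains $q(a,b)$ of Theorem~\ref{T:mineyev}, and redefine $q(a,b)$ to be the edge from $a$ to $b$ when these are adjacent. This changes them by a bounded amount.

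By the remark after Lemma~\ref{L:filling}, we can equivariantly choose $2$--chains $s(a,b,c)$ of bounded norm with boundary $q(a,b)+q(b,c)+q(c,a)$. When $a,b,c$ span a triangle, choose that triangle. Average over permutations to make $s$ alternating.

For four vertices, the alternating sum of the four chains $s$ is a cycle. It bounds a unique finite $3$--chain, whose norm is bounded by (M3). Let $\omega(a_0,a_1,a_2,a_3)$ be the sum of its coefficients. Then $\omega$ is a bounded, alternating, $G$--invariant cocycle, and it equals $1$ on each positively oriented tetrahedron of $\wt E$.

Let $\Delta$ be the space of finitely supported probability measures on $\mathcal V$, with the $\ell^1$ metric. Extend $\omega$ multilinearly, and define a $3$--form on $\Delta$ by
\[ \Omega(\xi_1,\xi_2,\xi_3)=6\,\omega(a,\xi_1,\xi_2,\xi_3). \]
Tangent vectors to $\Delta$ have total mass zero, so the cocycle identity shows that this does not depend on $a\in\mathcal V$. Thus $\Omega$ is a bounded, invariant form with constant coefficients. Its integral over the simplex spanned by $a_0,\dots,a_3$ is $\omega(a_0,\dots,a_3)$.

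Let $\iota\colon\wt E\to\Delta$ be the inclusion. Fix a smooth, compactly supported function $\beta\geq0$ that equals $1$ on $[0,2L]$. For $p$ within $L$ of $u(\wt E)$, let $v(p)\in\Delta$ be proportional to $a\mapsto\beta(d(p,u(a)))$. By Lemma~\ref{L:mult}, $v$ is smooth with bounded derivative. It is also equivariant, so $\eta=v^*\Omega$ is a bounded, $\rho(G)$--invariant $3$--form near $u(\wt E)$.

The straight-line homotopy from $\iota$ to $v\circ u$ is equivariant and Lipschitz. Let $U\subset E$ be a union of $|U|<\infty$ tetrahedra, with $|\partial U|$ boundary triangles. Stokes' theorem gives
\begin{equation}\label{E:stokes}
|U|=\int_U\iota^*\Omega=\int_Uu^*\eta+O(|\partial U|).
\end{equation}

Suppose every limit of $u$ has degree zero, and take $R$ from Lemma~\ref{L:split}(b). Compute $\int_Uu^*\eta$ by the area formula for the map $E\to\HH^3/\rho(G)$, whose fibers are the bijective images of those of $u$. For almost every $p$, the local degree of each piece of $u^{-1}(p)$ is the sum of the signs of the Jacobian on it. So the pieces whose images lie inside $U$ contribute nothing. Any other piece that meets $U$ lies in the $R$--neighborhood $N_R(\partial U)$. By \eqref{E:stokes}, we get
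\[ |U|\leq C\,\Vol(N_R(\partial U)) \]
for all $U$. Applied to larger and larger balls, this forces exponential growth, contrary to (M4).
\end{proof}

\begin{lemma}\label{L:alone}
If every limit of a realization $u'$ is surjective, then $u'$ has no companion.
\end{lemma}

\begin{proof}
There is $R$ with the following property: whenever $d(p,u'(x))\leq2$, some $y$ satisfies $d(x,y)\leq R$ and $d(p,u'(y))<1$. Indeed, otherwise some limit of $u'$ would omit a point. Fix a vertex $x'\in\wt E'$. Applying the property repeatedly along a geodesic gives, for every integer $j\geq1$,
\begin{equation}\label{E:lifting}
B(u'(x'),j)\subset N_1\big(u'(B(x',Rj))\big).
\end{equation}

Suppose $u''$ is a companion of $u'$, and that the two are obtained from $u_i$ and $\psi_i$ using $y_i$ and $x_i$ respectively. Let $\Gamma$ be generated by $\rho'(G')$ and $\rho''(G'')$, and let $q=\lim\psi_iu_i(y_i)$. Each element of $\Gamma$ is a limit of elements of $\psi_i\rho_i(G_i)\psi_i^{-1}$. By \eqref{E:thick}, every nontrivial element of $\Gamma$ moves $q$ at least $\epsilon$.

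By \eqref{E:lifting} and (M4), the ball $B(u'(x'),j)$ is covered by the $\rho'(G')$--translates of at most $V(Rj+1)$ balls of radius $L+1$. Hence the points of $\Gamma q$ in this ball lie in $O(V(Rj+1))$ orbits of $\rho'(G')$.

Choose a free subgroup $F\leq G''$ of rank two, and put
\[ F_0=\{g\in F\mid\rho''(g)\in\rho'(G')\}. \]
Words of length at most $j$ in $F$ move $q$ a distance $O(j)$. So they lie in $e^{o(j)}$ cosets $F_0g$. There are at least $3^j$ such words, and a coset of a cyclic subgroup contains at most $4j+1$ of them. Therefore $F_0$ is not cyclic, and it contains a non-commuting pair $a,b$.

The isometry $\rho''(a)$ is the limit of elements of $G_i$ moving $y_i$ a bounded distance. It is also the limit of elements moving $x_i$ a bounded distance. By \eqref{E:thick}, these elements coincide for large $i$. The same holds for $b$. We obtain non-commuting elements of $G_i$ that move both $x_i$ and $y_i$ a bounded distance. This contradicts Lemma~\ref{L:acyl}.
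\end{proof}

\subsection{Conclusion of the proof}
Let $\nu(u)$ be the largest $k$ such that, for every $R$, there are $k$ points of $\wt E$, pairwise at least $R$ apart, whose images under $u$ form a set of diameter less than $1$. This is finite by Lemma~\ref{L:mult}.

If $u'$ is a limit of $u$, then such configurations for $u'$ are approximated by configurations for $u$. So $\nu(u')\leq\nu(u)$. Suppose in addition that $u'$ has a surjective companion obtained from $u$. That companion supplies one more point, far from all the others, and so $\nu(u')<\nu(u)$.

\begin{proof}[Proof of Proposition~\ref{P:qi}]
We first show that every realization $u$ has nonzero degree. Choose a limit $u'$ of $u$ for which $\nu(u')$ is least. Any limit $u''$ of $u'$ is also a limit of $u$, so $\nu(u'')=\nu(u')$. Hence no companion of $u''$ obtained from $u'$ is surjective, and all such companions have degree zero. By Lemma~\ref{L:split}(a), $\deg u''=\deg u'$.

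Thus all limits of $u'$ have the same degree, and by Lemma~\ref{L:volume} it is not zero. In particular they are all surjective. By Lemma~\ref{L:alone}, $u'$ has no companion. Applying Lemma~\ref{L:split}(a) to $u$ gives $\deg u=\deg u'\neq0$.

So every realization is surjective, and by Lemma~\ref{L:alone} no realization has a companion. It follows that there is $R$ such that, for all realizations,
\[ d(u(x),u(y))\leq1\quad\Longrightarrow\quad d(x,y)\leq R. \]
Indeed, a sequence of counterexamples would produce a pair of companions. Given any $x,y\in\wt E$, divide the geodesic from $u(x)$ to $u(y)$ into segments of length at most $1$, and choose a preimage of each division point. This gives
\[ d(x,y)\leq R\,\big(d(u(x),u(y))+1\big). \]
Since $u$ is Lipschitz and surjective, it is a quasi-isometry.
\end{proof}

\section{Examples}\label{S:examples}

\subsection{Pseudo-Anosov homeomorphisms}

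\begin{proof}[Proof of Corollary~\ref{C:pA}]
The flat and hyperbolic lengths of closed geodesics are comparable, since the differential is uniform. The map $f$ takes flat geodesics to flat geodesics. The horizontal or the vertical variation of such a geodesic is at least half of its length, and these are multiplied by $\lambda^k$ under $f^k$ and $f^{-k}$ respectively. So $f$ flares, and Theorem~\ref{T:main} applies.

The continuous extension is given by Theorem~\ref{T:combination} and the quasi-isometry in (3). Its image is the limit set of $\rho(\pi_1X)$. This is the whole sphere, because the quotient has injectivity radius bounded above.
\end{proof}

Branched covers give a supply of uniform differentials.

\begin{lemma}\label{L:branched}
Let $\Sigma_0$ be a closed Riemann surface of positive genus. Let $\pi\colon X\to\Sigma_0$ be a cover branched only over $z_0$, with all local degrees over $z_0$ between $2$ and some $b$. Then $X$ is hyperbolic with injectivity radius bounded below. If $q\neq0$ is a quadratic differential on $\Sigma_0$ that is holomorphic except for at most a simple pole at $z_0$, then $\pi^*q$ is uniform.
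\end{lemma}

\begin{proof}
Let $g_m$ be the conformal hyperbolic metric on $\Sigma_0$ with cone angle $2\pi/m$ at $z_0$. The Ahlfors--Schwarz lemma shows that $X$ is hyperbolic, with metric between $\pi^*g_2$ and $\pi^*g_{b!}$. A short loop in $X$ therefore projects into a small disk, and so is null-homotopic. Since $\Sigma_0$ is compact, the lifts of $g_2$, $g_{b!}$ and $|q|$ to $\wt X$ are all quasi-isometric.
\end{proof}

\begin{example}
Let $X$ be any square-tiled translation surface of subexponential growth whose vertices have angles between $4\pi$ and some fixed bound. Suppose each horizontal and each vertical row of squares closes up with length dividing $m$. The Thurston--Veech construction \cite{Ho} gives an affine homeomorphism $f$ with derivative
\[ \begin{pmatrix}1&m\\0&1\end{pmatrix}\begin{pmatrix}1&0\\m&1\end{pmatrix}. \]
It is a product of two multitwists, so it moves points a bounded distance. By Lemma~\ref{L:branched} it is uniformly pseudo-Anosov, and Corollary~\ref{C:pA} applies.
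\end{example}

\subsection{Hyperbolic mapping tori of a one-ended surface}

\begin{construction}\label{construction}
Let $\Sigma_0$ be a closed hyperbolic surface of genus two. Let $\Sigma$ be the $\Z^2$--cover pulled back under a degree one map to the torus. Every nontrivial normal subgroup of $\pi_1\Sigma_0$ has full limit set, and so contains a filling element. Choose a filling closed geodesic $\gamma\colon S^1\to\Sigma_0$ in the commutator subgroup of $\pi_1\Sigma$. The complement of its graph in $\Sigma_0\times S^1$ is the mapping torus of a point-pushing map, which is pseudo-Anosov by Kra's theorem \cite{Kra}.

The preimage $\mathcal L\subset\Sigma\times S^1$ of the graph is a link with components indexed by $\Z^2$. Each component has zero intersection number with $H_2(\Sigma\times S^1)$, because the lifts of $\gamma$ are null-homologous in $\Sigma$. So the meridians form a basis of a direct summand of $H_1(\Sigma\times S^1-\mathcal L)$.

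Let $a\colon\Z^2\to\{1,2\}$ be \emph{any} function taking the value $1$ infinitely often. Choose a $\Z/6$--cover of $\Sigma\times S^1$ branched over $\mathcal L$ in which the meridians have monodromies given by $a$. It is the mapping torus of a homeomorphism $f_a$ of a one-ended surface of infinite genus, and $f_a$ is a lift of the point-pushing map.
\end{construction}

\begin{proposition}
For every $a$ as in Construction~\ref{construction}, $M_{f_a}$ admits a complete hyperbolic metric.
\end{proposition}

\begin{proof}
The local degrees are $3$ and $6$, so $f_a$ is uniformly pseudo-Anosov by Lemma~\ref{L:branched}. As a finite branched cover of $\Sigma\times S^1$, its mapping torus has at most quadratic growth. Exhaust $\Sigma$ by compact subsurfaces $Y$ with geodesic boundary. By Corollary~\ref{C:pA} and Theorem~\ref{T:main}, it suffices to show that the preimage of $\mathcal T=\partial Y\times S^1$ is incompressible.

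Suppose it is not. The equivariant loop theorem \cite{MY} gives a disk $B\subset\Sigma\times S^1$ meeting $\mathcal T$ in $\partial B$ and meeting $\mathcal L$ at most once, such that $\partial B$ bounds no disk in $\mathcal T$ meeting $\mathcal L$ at most once. Since $\mathcal T$ is incompressible, $\partial B$ bounds a disk $B'\subset\mathcal T$, which must meet $\mathcal L$ at least twice.

Lift the sphere $B\cup B'$ to $\HH^2\times\R$. Each lift of a component of $\mathcal L$ is a proper line lying over a geodesic. It crosses the sphere an even number of times, and it crosses the vertical plane containing $B'$ at most once. So at least two such lines cross $B$, a contradiction.
\end{proof}

\end{document}
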